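\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title{Optimal growth bounds for vortex columns in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the three-dimensional Euler equations linearized at a columnar
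vortex whose vorticity and Richardson function are nonincreasing. We
prove that the evolution group in the energy space grows at most like
$|t|^{3/2}$, with a universal constant. This improves the
sub-exponential bound of Gallay and Smets, who left polynomial growth
as an open problem. The rate is attained by Rankine's vortex and, up to
a sub-polynomial factor, by the Lamb-Oseen vortex. We also show that
the assumption on the Richardson function cannot be dropped: there
exist smooth vortices with positive and strictly decreasing vorticity
which are spectrally unstable.
\end{abstract}

\section{Introduction}\label{sec1}

A vortex column with positive and radially decreasing vorticity is
stable under planar perturbations \cite{MP}, and it satisfies
Rayleigh's criterion for stability under axisymmetric perturbations
\cite{Ra}. The general three-dimensional problem goes back to Kelvin
\cite{Ke}. It is much harder, because the waves carried by the vortex
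core interact with the differential rotation in critical layers.
Adapting the theory of stratified shear flows due to Miles \cite{Mi}
and Howard \cite{Ho}, Howard and Gupta \cite{HG} excluded unstable
modes when a local Richardson number is everywhere at least $1/4$.
This condition fails for perturbations with long vertical wavelength.

Spectral stability for all wave numbers was proved by Gallay and Smets
\cite{GS1}, under the additional assumption that the Richardson number
decreases with the distance to the axis. In \cite{GS2} the same authors
deduced that the linearized group grows sub-exponentially in the energy
space. Both proofs proceed in part by contradiction, and they leave two
questions open. Is the growth polynomial \cite[Remark~1.3]{GS2}? Is the
additional assumption more than a technical limitation
\cite[Section~1.2]{GS1}? The later results we are aware of concern
other situations, such as the instability of columns with axial flow
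\cite{AO} or the dispersion of axisymmetric perturbations of
non-localized rotating flows \cite{MRZ}. In this paper we answer both
questions positively, and we determine the optimal growth exponent.

We now describe the setting. In cylindrical coordinates $(r,\theta,z)$,
a columnar vortex is a stationary Euler flow in $\R^3$ with velocity
$r\Omega(r)e_\theta$ and vorticity $W(r)e_z$, where
\begin{equation}\label{eq:OmW}
  \Omega(r) \,=\, \frac{1}{r^2}\int_0^r W(\rho)\rho\dd\rho\,, \qquad
  S \,:=\, -r\partial_r\Omega \,=\, 2\Omega - W\,.
\end{equation}
Let $X$ be the space of divergence-free vector fields in $L^2(\R^3)^3$,
and $\PP$ the orthogonal projection onto $X$. The linearized Euler
equations read $\partial_t u = Lu$, where
\begin{equation}\label{eq:Ldef}
  Lu \,=\, \PP\bigl(-\Omega\,\partial_\theta u + 2\Omega u_\theta\,e_r
  - W u_r\,e_\theta\bigr)
\end{equation}
and $\partial_\theta$ acts on the components $(u_r,u_\theta,u_z)$. If
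$W$ is bounded, $L$ generates a strongly continuous group in $X$, see
Section~\ref{sec21}. We use the following hypotheses.

\smallskip\noindent{\bf Assumption A1:} {\em The function
$W : (0,\infty) \to [0,\infty)$ is bounded and nonincreasing, and
$\Gamma := \int_0^\infty W(r) r\dd r \in (0,\infty)$.} We write $W(0)$
for its limit at the origin.

\smallskip\noindent{\bf Assumption A2:} {\em The Richardson function
$J : (0,\infty) \to [0,\infty]$ defined by
\[
  J \,=\, \frac{r^2\Phi}{S^2}\,, \qquad \hbox{where}\quad
  \Phi \,=\, 2\Omega W\,,
\]
is nonincreasing.} Note that $\Phi$ and $S$ never vanish simultaneously.

\smallskip
These conditions are weaker than assumptions H1, H2 in \cite{GS2}.
Indeed, H1 requires in addition to A1 that $W \in C^2([0,\infty))$,
$W'(0) = 0$, $W'(r) < 0$ for $r > 0$, and $r^3W'(r) \to 0$ at infinity.
Assumption H2 requires that $J' < 0$ and $rJ'(r) \to 0$ at infinity.
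Both hold for the Lamb-Oseen vortex $W = 2e^{-r^2}$ and the
Kaufmann-Scully vortex $W = 2(1+r^2)^{-2}$, see \cite{GS1}. Our
assumptions also cover Rankine's vortex $W = 2\cdot 1_{\{r<1\}}$. The
main theorem of \cite{GS2} states that, under H1 and H2, for every
$\epsilon > 0$ there exists $C_\epsilon$ such that
\begin{equation}\label{eq:GS}
  \|e^{tL}\|_{X\to X} \,\le\, C_\epsilon\,e^{\epsilon|t|}\,,
  \qquad t \in \R\,.
\end{equation}
Our main result is the following.

\begin{thm}\label{thm:main}
There exists a universal constant $C$ such that, for every profile
satisfying A1 and A2,
\begin{equation}\label{eq:main}
  \|e^{tL}\|_{X\to X} \,\le\, C\bigl(1 + W(0)|t|\bigr)^{3/2}\,,
  \qquad t \in \R\,.
\end{equation}
\end{thm}

The exponent cannot be lowered, even under assumptions H1 and H2.

\begin{thm}\label{thm:lower}
If $W$ satisfies A1, A2 and has bounded support, there exists $c > 0$
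such that $\|e^{tL}\|_{X\to X} \ge c|t|^{3/2}$ for large $|t|$. For the
Lamb-Oseen vortex, there exists $C > 0$ such that, for large $|t|$,
\[
  \|e^{tL}\|_{X\to X} \,\ge\, |t|^{3/2}\,e^{-C\sqrt{\log|t|}}\,.
\]
\end{thm}

Finally, without an assumption such as A2, even \eqref{eq:GS} fails. We
denote by $L_{m,k}$ the restriction of $L$ to fields whose components
are proportional to $e^{im\theta+ikz}$.

\begin{thm}\label{thm:unstable}
Given an integer $m \ge 2$ and $k > 0$, there exists $A > 0$ such that,
for all sufficiently small $\epsilon > 0$, the operator $L_{m,k}$
associated with the profile
\begin{equation}\label{eq:Weps}
  W_\epsilon(r) \,=\, \frac{2}{(1+r^2)^2} +
  \frac{2A}{(1+r^2/\epsilon^2)^2}
\end{equation}
has an eigenvalue with positive real part. In particular
$\|e^{tL}\|_{X\to X}$ grows exponentially, although $W_\epsilon$
satisfies H1.
\end{thm}

\begin{rem}
By Theorem~\ref{thm:main}, one can take
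$C_\epsilon = \cO(\epsilon^{-3/2})$ in \eqref{eq:GS}, and
$\|(s-L)^{-1}\| = \cO(|\Re s|^{-5/2})$ as $\Re s \to 0$. The proof does
not use the spectral stability theorem of \cite{GS1}, and it gives a
short new argument for the absence of unstable eigenvalues, see
Remark~\ref{rem:spectral}. We do not claim that the rate $|t|^{3/2}$ is
attained by every profile.
\end{rem}

\begin{rem}
Theorem~\ref{thm:lower} is due to a resonance between a Kelvin wave and
a perturbation located at its critical radius. This mechanism is known
in the physical literature on transient growth \cite{AB,PH,RS}. In
Theorem~\ref{thm:unstable}, a Kelvin wave of the large vortex is
over-reflected by the small core. Over-reflection is a familiar source
of instability for stratified vortices, see for instance \cite{LB}.
\end{rem}

\begin{rem}\label{rem:normal}
Rescaling space and time, we assume everywhere except in
Section~\ref{sec52} that $W(0) = 2$ and $\Gamma = 1$. Then
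$0 \le W \le 2\Omega \le 2\min(1,r^{-2})$, so that $0 \le S \le 2$ and
$q := W/(2\Omega) \in [0,1]$.
\end{rem}

The paper is organized as follows. In Section~\ref{sec2} we reduce
Theorem~\ref{thm:main} to an $L^2$ estimate, on vertical lines, for one
component of the adjoint resolvent. In Section~\ref{sec3} we associate
a positive quadratic form with the resolvent equation. We use there
Howard's substitution \cite{Ho,HG}, which divides the unknown by a
power of the Doppler-shifted frequency; the new point is to let the
exponent depend on the spectral parameter. In Section~\ref{sec4} we
control the integral of that form by a differential inequality.
Theorems~\ref{thm:lower} and \ref{thm:unstable} are proved in
Section~\ref{sec5}, and the Appendix contains elementary bounds on the
profile. In Sections~\ref{sec2}--\ref{sec4} all constants are
universal, including those implied by the symbol $\lesssim$.

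\section{Main steps of the proof}\label{sec2}

\subsection{Fourier decomposition and the adjoint equation}\label{sec21}

For $m \in \Z$ and $k \ne 0$, let $\PP_{m,k}$ be the orthogonal
projection onto
\[
  X_{m,k} \,=\, \Bigl\{u \in L^2(\R_+,r\dd r)^3 \,\Big|\,
  \frac1r\partial_r(ru_r) + \frac{im}{r}u_\theta + iku_z = 0\Bigr\}\,.
\]
The operator $L_{m,k}$ is given by \eqref{eq:Ldef} with $\PP_{m,k}$ and
$im$ in place of $\PP$ and $\partial_\theta$. It is bounded in
$X_{m,k}$, and $|\Re\langle L_{m,k}u,u\rangle| \le
\frac12\|S\|_{L^\infty}\|u\|^2$. Hence the direct integral of the
groups $e^{tL_{m,k}}$ is a strongly continuous group $e^{tL}$ in $X$.
Since $X_{m,k} = \mathrm{diag}(1,1,1/k)X_{m,1}$, the projection
$\PP_{m,k}$ is norm continuous in $k \neq 0$, and Parseval's theorem
gives
\begin{equation}\label{eq:sup}
  \|e^{tL}\| \,=\, \sup_{m\in\Z}\,\sup_{k\ne0}\,\|e^{tL_{m,k}}\|\,.
\end{equation}
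Using complex conjugation and the reflection $u_z \mapsto -u_z$, we may
assume that $m \ge 0$ and $k > 0$. The antiunitary map
$u \mapsto (\bar u_r,-\bar u_\theta,-\bar u_z)$ preserves $X_{m,k}$ and
anticommutes with $L_{m,k}$. Therefore
\begin{equation}\label{eq:Gnorm}
  \|e^{tL_{m,k}}\| \,=\, \|e^{-tL_{m,k}}\| \,=\, \|e^{tG}\|\,, \qquad
  \sigma(L_{m,k}) \,=\, \sigma(G)\,,
\end{equation}
where $G = -L_{m,k}^*$ is given by
\[
  G\xi \,=\, \PP_{m,k}\bigl(-im\Omega\,\xi + W\xi_\theta\,e_r
  - 2\Omega\xi_r\,e_\theta\bigr)\,.
\]
(This is the classical equation for the Lagrangian displacement of an
isovortical perturbation.) As $\Re\langle G\xi,\xi\rangle =
-\Re\langle S\xi_r,\xi_\theta\rangle$, the solution $\xi(t) = e^{tG}f$
satisfies
\begin{equation}\label{eq:energy}
  \|\xi(t)\| \,\le\, \|f\| + \int_0^t \|S\xi_r(t')\|\dd t'\,,
  \qquad t \ge 0\,.
\end{equation}

If $m = 0$, the projection does not act on the azimuthal component, so
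that $\partial_t\xi_\theta = -2\Omega\xi_r$ and the quantity
$\|\xi_r\|^2 + \|\xi_z\|^2 + \|q^{1/2}\xi_\theta\|^2$ is conserved.
Thus $\|\xi_r(t)\| \le \|f\|$, and $\|e^{tG}\| \le 1+2t$ by
\eqref{eq:energy}. From now on we assume that $m \ge 1$.

\subsection{The scalar resolvent equation}\label{sec22}

We set $K = (m^2+k^2r^2)^{1/2}$ and introduce the variable $x \in \R$
defined by ${\rm d}x = K\dd r/r$. In what follows, primes denote
derivatives with respect to $x$. Let
\[
  \alpha \,=\, \frac{K'}{2K} \,=\, \frac{k^2r^2}{2K^3} \in
  \Bigl[0,\frac12\Bigr]\,, \qquad D \,=\, \partial_x + \alpha\,, \qquad
  \Lambda \,=\, D^*D + 1\,.
\]
We equip $H^1(\R)$ with the norm defined by
$\|\psi\|_1^2 = \|D\psi\|_{L^2}^2 + \|\psi\|_{L^2}^2$, and we denote
\[
  \nu = \frac{kr}{K}\,, \quad N = \nu\,\Phi^{1/2}\,, \quad
  V_0 = \frac{mW}{K}\,, \quad V_1 = \frac{2m\Omega}{K}\,, \quad
  \Sigma = V_1 - V_0 = -m\Omega'\,.
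\]
These five functions take values in $[0,2]$. Moreover, by
Lemma~\ref{lem:profile} in the Appendix,
\begin{equation}\label{eq:profile}
  \Sigma \,\le\, 4\ell\,, \qquad S^3 \,\le\, 2(\Sigma/\ell)^2\,,
  \qquad\hbox{where}\quad \ell \,=\, \frac{m}{(m^2+k^2)^{1/2}} \,\le\, 1\,.
\end{equation}
Since $V_0$ and $V_1$ are nonincreasing, $Z_j := -V_j' + 2\alpha V_j$
is a finite nonnegative measure for $j = 0,1$. We write it as if it
had a density. For $\psi,\varphi \in H^1(\R)$ we have
\begin{equation}\label{eq:IBP}
  \int Z_j\,\psi\varphi\dd x \,=\,
  \int V_j\,(\psi D\varphi + \varphi D\psi)\dd x\,.
\end{equation}

Given $\xi \in X_{m,k}$, we define
\[
  \chi \,=\, rK^{-1/2}\xi_r\,, \qquad
  \beta \,=\, rK^{-3/2}(m\xi_z - kr\xi_\theta)\,.
\]
Incompressibility means that $rK^{-3/2}(m\xi_\theta + kr\xi_z) = iD\chi$.
Hence the map $\xi \mapsto (\chi,\beta)$ is unitary from $X_{m,k}$ onto
$H^1(\R)\times L^2(\R)$, and
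$rK^{-1/2}\xi_\theta = i(m/K)D\chi - \nu\beta$.

\begin{lem}\label{lem:system}
The equation $\partial_t\xi = G\xi$ is equivalent to
\begin{equation}\label{eq:system}
  \Lambda(\partial_t + im\Omega)\chi \,=\, iZ_0\chi - \nu W\beta\,,
  \qquad (\partial_t + im\Omega)\beta \,=\, 2\nu\Omega\chi\,.
\end{equation}
\end{lem}

\begin{proof}
If $\tilde\xi \in X_{m,k}$ has coordinates $(\varphi,\upsilon)$, then
\begin{align*}
  \langle G\xi,\tilde\xi\rangle \,=\, \int\Bigl\{
  &-im\Omega\bigl(D\chi D\bar\varphi + \chi\bar\varphi
  + \beta\bar\upsilon\bigr) + iV_1\chi D\bar\varphi
  + iV_0\bar\varphi D\chi \\
  &+ 2\nu\Omega\chi\bar\upsilon - \nu W\beta\bar\varphi\Bigr\}\dd x\,.
\end{align*}
We conclude using the identity
$m\Omega D\chi = D(m\Omega\chi) + (V_1-V_0)\chi$ and \eqref{eq:IBP}.
\end{proof}

For $s = a+i\tau$ with $a > 0$, we set
\[
  \gamma \,=\, s + im\Omega\,, \qquad
  \zeta \,=\, -i\gamma \,=\, \tau + m\Omega - ia\,, \qquad
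  T \,=\, \Lambda - \frac{Z_0}{\zeta} - \frac{N^2}{\zeta^2}\,.
\]
The operator $T$ maps $H^1(\R)$ to $H^{-1}(\R)$, and we write
$\langle T\psi,\varphi\rangle = \int (T\psi)\bar\varphi\dd x$. If $f$
has coordinates $(\chi_0,\beta_0)$, Lemma~\ref{lem:system} shows that
the equation $(s-G)\xi = f$ is equivalent to
\begin{equation}\label{eq:res}
  T(\gamma\chi) \,=\, \Lambda\chi_0 - \frac{\nu W\beta_0}{\gamma}\,,
  \qquad \gamma\beta \,=\, \beta_0 + 2\nu\Omega\chi\,.
\end{equation}
We modify the unknown to obtain a source term that decays as
$|\tau| \to \infty$.

\begin{lem}\label{lem:scalar}
Assume that $(s-G)\xi = f$. Let
$(\chi_1,\beta_1) = (\chi_0,\beta_0)/(1+\gamma)$ and
$\psi = \gamma(\chi-\chi_1)$. Then
\begin{equation}\label{eq:scalar}
  T\psi \,=\, g_0 + D^*g_1 + \frac{N}{\zeta}\,g_2\,,
\end{equation}
where $g = (g_0,g_1,g_2)$ is holomorphic in $s$ and satisfies
\begin{equation}\label{eq:gbound}
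  |g| \,\le\, \frac{F}{1+|\zeta|}\,, \qquad
  |\partial_s g| \,\le\, \frac{F}{(1+|\zeta|)^2}\,,
\end{equation}
for a function $F = F(x)$, independent of $s$, with
$\|F\|_{L^2} \lesssim \|f\|$.
\end{lem}

\begin{proof}
By \eqref{eq:res}, $T\psi = (\Lambda + iZ_0)\chi_1 - \nu W\beta_1
- \gamma^{-1}(N^2\chi_1 + \nu W\beta_1)$. In view of \eqref{eq:IBP} and
of the relation $\nu W = Nq^{1/2}$, this is \eqref{eq:scalar} with
\[
  g_0 = \chi_1 + iV_0D\chi_1 - \nu W\beta_1\,, \quad
  g_1 = D\chi_1 + iV_0\chi_1\,, \quad
  g_2 = i(N\chi_1 + q^{1/2}\beta_1)\,.
\]
As $\gamma' = -i\Sigma$ and $\sqrt2\,|1+\gamma| \ge 1+|\zeta|$, we can
take $F = C(|\chi_0| + |D\chi_0| + |\beta_0|)$.
\end{proof}

\subsection{The integrated resolvent estimate}\label{sec23}

The following statement is proved in Sections~\ref{sec3} and \ref{sec4}.

\begin{prop}\label{prop:main}
Assume A1 and A2, and let $m \ge 1$, $k > 0$. Then $G$ has no spectrum
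in the half-plane $\Re s > 0$. For $f \in X_{m,k}$ and $0 < a \le 8$,
\begin{equation}\label{eq:intres}
  \int_\R \bigl\|S\,\bigl[(a+i\tau-G)^{-1}f\bigr]_r\bigr\|^2\dd\tau
  \,\lesssim\, \frac{\|f\|^2}{a^2}\,.
\end{equation}
\end{prop}

\noindent{\bf End of the proof of Theorem~\ref{thm:main}.}
Let $\xi(t) = e^{tG}f$. Since $G$ is bounded and has no spectrum in the
right half-plane, $e^{-at}\xi(t)$ decays exponentially for every
$a > 0$. By Plancherel's theorem, \eqref{eq:intres} gives
\[
  \int_0^\infty e^{-2at'}\|S\xi_r(t')\|^2\dd t' \,\lesssim\,
  a^{-2}\|f\|^2\,.
\]
For $t \ge 1$ we choose $a = 1/t$. The Cauchy-Schwarz inequality and
\eqref{eq:energy} then yield $\|\xi(t)\| \lesssim t^{3/2}\|f\|$. For
$0 \le t \le 1$ we have $\|e^{tG}\| \le e$, and the case $m = 0$ was
treated in Section~\ref{sec21}. Estimate \eqref{eq:main} now follows
from \eqref{eq:sup} and \eqref{eq:Gnorm}. \qed

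\section{Estimates for the scalar equation}\label{sec3}

In this section $s = a+i\tau$ with $a > 0$. We write
$\zeta = |\zeta|e^{-i\phi}$, where $\phi = \phi(x,s) \in (0,\pi)$. Then
\begin{equation}\label{eq:phi}
  \sin\phi \,=\, \frac{a}{|\zeta|}\,, \qquad \zeta' \,=\, -\Sigma\,,
  \qquad \phi' \,=\, \frac{a\Sigma}{|\zeta|^2} \,\ge\, 0\,.
\end{equation}
For fixed $s$, the function $\phi$ stays in a compact subset of
$(0,\pi)$.

\subsection{A positive quadratic form}\label{sec31}

Let $d_*(x) \in [0,\frac12]$ be defined by
$d_*(1-d_*) = \min\{\frac14,\,k^2J/m^2\}$. By assumption A2, the
function $d_*$ is nonincreasing. Moreover
$N^2 \ge d_*(1-d_*)\Sigma^2$, with equality where $d_* < \frac12$. We
choose the exponent
\begin{equation}\label{eq:ddef}
  d \,=\, d(s) \,=\, \sup_{x\in\R}\,\min\{d_*(x),\delta(x,s)\}
  \in \Bigl[0,\frac12\Bigr)\,, \qquad
  \delta \,=\, \Bigl(1-\frac{\pi}{2\phi}\Bigr)_+\,,
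\end{equation}
and we denote
\[
  \vt \,=\, 2d\phi\,, \qquad R_d \,=\, N^2 - d(1-d)\Sigma^2\,, \qquad
  Z_d \,=\, (1-d)Z_0 + dZ_1\,.
\]
As the sine is concave on $[0,\pi]$, we have
\begin{equation}\label{eq:concave}
  \sin\vt \,\ge\, 2d\sin\phi\,, \qquad
  \sin(\phi-\vt) \,\ge\, (1-2d)\sin\phi\,.
\end{equation}

\begin{lem}\label{lem:d}
i) We have $R_d \ge 0$ where $2\phi-\vt < \pi$, and $R_d \le 0$ where
$2\phi-\vt > \pi$.\\[1mm]
ii) For each $x$, the function $\vt$ is locally Lipschitz in $(a,\tau)$,
and its gradient in these variables satisfies almost everywhere
\begin{equation}\label{eq:grad}
  a|\nabla\vt|^2 \,\le\, -8\,\partial_\tau\vt\,.
\end{equation}
\end{lem}

\begin{proof}
i) If $2\phi-\vt > \pi$ at $x$, then $\delta(x) > d$. Hence
$d_*(x) \le d < \frac12$ and $R_d(x) \le 0$. Assume that
$2\phi-\vt < \pi$ at $x$. The case $d = 0$ is obvious, and if $d > 0$
then $\delta(x) < d$. As $\delta$ is nondecreasing and $d_*$ is
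nonincreasing, \eqref{eq:ddef} implies
$d \le \max\{\delta(x),d_*(x)\}$. Thus $d_*(x) \ge d$ and
$R_d(x) \ge 0$.

ii) The set $\Delta_a = \{p \in \R^2 \,|\, a|p|^2 \le -p_2\}$ is a
closed disk containing the origin. Consider the locally Lipschitz
functions of $(a,\tau)$ whose gradient lies in $\Delta_a$ almost
everywhere. This class is locally equicontinuous. It is stable under
minima and maxima and, by convexity, under locally uniform limits.
Hence it is stable under suprema of bounded families. It contains the
constants, and it contains $\phi(x,\cdot)$ because
$\nabla\phi = |\zeta|^{-1}(\cos\phi,-\sin\phi)$. Since
$0 \le {\rm d}\delta/{\rm d}\phi \le 1$, it also contains
$\delta(x,\cdot)$, and therefore $d$. We conclude that
$\nabla\vt = 2d\nabla\phi + 2\phi\nabla d \in (1+2\pi)\Delta_a
\subset 8\Delta_a$.
\end{proof}

For $\psi \in H^1(\R)$, we set
\[
  D_d\psi \,=\, \zeta^dD(\zeta^{-d}\psi) \,=\,
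  D\psi + \frac{d\,\Sigma}{\zeta}\,\psi\,, \qquad
  E \,=\, |D_d\psi|^2 + |\psi|^2\,.
\]

\begin{lem}\label{lem:Q}
The quantity $Q := -\Im\langle T\psi,e^{i\vt}\psi\rangle$ satisfies
\begin{equation}\label{eq:Q}
  Q \,=\, \int\Bigl\{E\sin\vt + Z_d\sin(\phi-\vt)\frac{|\psi|^2}{|\zeta|}
  + R_d\sin(2\phi-\vt)\frac{|\psi|^2}{|\zeta|^2}\Bigr\}\dd x\,,
\end{equation}
and the three terms in the integrand are nonnegative.
\end{lem}

\begin{proof}
Applying \eqref{eq:IBP} to $\psi/\zeta$ and $\bar\varphi$, we find
\[
  \int\frac{\Sigma}{\zeta}\,(\psi D\bar\varphi + \bar\varphi D\psi)\dd x
  \,=\, \int\Bigl(\frac{Z_1-Z_0}{\zeta} - \frac{\Sigma^2}{\zeta^2}\Bigr)
  \psi\bar\varphi\dd x\,.
\]
It follows that
\[
  \langle T\psi,\varphi\rangle \,=\, \int\Bigl\{D_d\psi\,D_d\bar\varphi
  + \Bigl(1 - \frac{Z_d}{\zeta} - \frac{R_d}{\zeta^2}\Bigr)
  \psi\bar\varphi\Bigr\}\dd x\,.
\]
By \eqref{eq:phi} we have $i\vt' = d\,\Sigma(\zeta^{-1}-\bar\zeta^{-1})$,
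hence $D_d(e^{-i\vt}\bar\psi) = e^{-i\vt}\,\overline{D_d\psi}$. Thus,
for any real, bounded and Lipschitz function $w$,
\begin{equation}\label{eq:weighted}
\begin{split}
  \langle T\psi,we^{i\vt}\psi\rangle \,=\, &\int w\Bigl\{e^{-i\vt}E
  - e^{i(\phi-\vt)}Z_d\frac{|\psi|^2}{|\zeta|}
  - e^{i(2\phi-\vt)}R_d\frac{|\psi|^2}{|\zeta|^2}\Bigr\}\dd x \\
  &+ \int w'e^{-i\vt}\bar\psi\,D_d\psi\dd x\,.
\end{split}
\end{equation}
Taking $w = 1$ gives \eqref{eq:Q}. The signs follow from
\eqref{eq:concave} and Lemma~\ref{lem:d}.
\end{proof}

\begin{rem}\label{rem:spectral}
If $T\psi = 0$, then $Q = 0$. Under H1 the measure $Z_d$ has a positive
density, so that $\psi = 0$. This recovers the absence of unstable
eigenvalues proved in \cite{GS1}. The choice $d = \frac12$ in
\eqref{eq:Q} corresponds to the identity of Howard and Gupta \cite{HG}.
\end{rem}

\subsection{Weighted energy estimates}\label{sec32}

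The form $Q$ degenerates when $d$ is close to $0$ or $\frac12$. To
quantify its coercivity, we set
\[
  \lambda \,=\, \frac{a}{\ell}\,, \qquad
  \mu \,=\, \frac{a}{|\zeta|+8\ell}\,, \qquad
  \cL \,=\, 1+\log_+\frac1\lambda\,, \qquad
  \kappa \,=\, \begin{cases} 1 & \hbox{if } d \le \frac14\,,\\
  \cL & \hbox{if } d > \frac14\,.\end{cases}
\]
Note that $\mu \le \sin\phi$ everywhere, and that $\sin\phi \le 9\mu$
where $|\zeta| \ge \ell$. The set
$\{|\zeta| \le \ell\} = \{\sin\phi \ge \lambda\}$ is empty if
$\lambda > 1$. We begin with two inequalities of Hardy type.

\begin{lem}\label{lem:hardy}
For any $\psi \in H^1(\R)$,
\[
  d\int_{|\zeta|\le\ell}\phi'|\psi|^2\dd x \,\lesssim\, \kappa Q\,,
  \qquad d\int\mu\,\Sigma^2\frac{|\psi|^2}{|\zeta|^2}\dd x
  \,\lesssim\, \kappa Q\,.
\]
\end{lem}

\begin{proof}
Let $h$ be a Lipschitz function of $\phi$. We have
$\psi' = D_d\psi - \alpha\psi - d\,\Sigma\psi/\zeta$ and
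$\Re(\Sigma/\zeta) = \phi'\cot\phi$. Since $(h|\psi|^2)'$ has zero
integral, we obtain
\begin{equation}\label{eq:hardy}
  \int\bigl(\partial_\phi h - 2d\,h\cot\phi\bigr)\phi'|\psi|^2\dd x
  \,\le\, 2\int|h|E\dd x\,.
\end{equation}
For $h = \sin(2d\phi)$, the factor in parentheses equals
$2d\sin(\phi-\vt)/\sin\phi$, so \eqref{eq:concave} gives
\begin{equation}\label{eq:hardy2}
  d(1-2d)\int\phi'|\psi|^2\dd x \,\le\, Q\,.
\end{equation}
This proves the first inequality when $d \le \frac14$. If $d > \frac14$
and $\lambda \le 1$, we take $h = j(\phi)\sin\phi$, where $j(\pi/2) = 0$
and $\partial_\phi j = 1_{\{\sin\phi\ge\lambda\}}/\sin\phi$. Then
$|j| \le \log(2/\lambda)$, and the factor in parentheses is
$1_{\{|\zeta|\le\ell\}} + (1-2d)j\cos\phi$. By \eqref{eq:hardy},
\eqref{eq:hardy2} and \eqref{eq:concave},
\[
  d\int_{|\zeta|\le\ell}\phi'|\psi|^2\dd x \,\le\, 2\log(2/\lambda)\,Q\,.
\]
The second inequality follows from the first one. Indeed, since
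$\Sigma \le 4\ell$, we have $\mu\Sigma^2/|\zeta|^2 \le \phi'$
everywhere, and $d\,\mu\Sigma^2/|\zeta|^2 \le 8\sin\vt$ where
$|\zeta| > \ell$.
\end{proof}

From now on $\psi$ is as in Lemma~\ref{lem:scalar}. We introduce the
vector $U = (\psi,D\psi,N\psi/\zeta)$ and the quantities
\[
  \cE = \int\mu\Bigl(|U|^2 + d\,\Sigma^2\frac{|\psi|^2}{|\zeta|^2}\Bigr)
  \dd x\,, \quad
  P = \Im\int e^{i\vt}\,\bar g\cdot U\dd x\,, \quad
  \Pi = \int\frac{aF^2}{|\zeta|^2}\dd x\,.
\]
The definitions and \eqref{eq:gbound} imply that
\begin{gather}\label{eq:Ubound}
  |U|^2 \,\lesssim\, E + \bigl((R_d)_+ + d\,\Sigma^2\bigr)
  \frac{|\psi|^2}{|\zeta|^2}\,, \\ \label{eq:gPi}
  \int\mu|g|^2\dd x \,\le\, \int\frac{\sin^2\phi}{\mu}\,|g|^2\dd x
  \,\le\, 8\Pi\,.
\end{gather}

\begin{lem}\label{lem:coercive}
There exists a constant $C_0$ such that
\begin{gather}\label{eq:coer1}
  \cE \,\lesssim\, \kappa Q + \Pi\,, \\ \label{eq:coer2}
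  \int_{|\zeta|>\ell}(\sin\phi+\sin\vt)|U|^2\dd x \,\lesssim\, Q + \cE\,,
  \\ \label{eq:coer3}
  P + C_0\kappa\Pi \,\ge\, \tfrac12\,Q\,.
\end{gather}
\end{lem}

\begin{proof}
We use the real part of \eqref{eq:weighted} with
$w = \min\{\mu,2(\phi-\vt)\}$. If $d \le \frac14$, then $w = \mu$ and
$|w'| \le \mu/2$. For any $d$, \eqref{eq:phi} gives
$|w'| \le w\Sigma/|\zeta|$. So in all cases
\begin{equation}\label{eq:wprime}
  |w'| \,\le\, \mu\Bigl(\frac12 + \frac{4d\,\Sigma}{|\zeta|}\Bigr)\,,
  \qquad |w'\psi D_d\psi| \,\le\, \frac{\mu}{2}E
  + 16d^2\mu\,\Sigma^2\frac{|\psi|^2}{|\zeta|^2}\,.
\end{equation}
We claim that, with $t = 2\phi-\vt$,
\begin{gather*}
  w\cos\vt \,\ge\, \mu - 4\sin\vt\,, \qquad
  w\cos(\phi-\vt) \,\le\, 2\sin(\phi-\vt)\,, \\
  -w\cos t \,\ge\, \frac\mu2 - 6\sin t \quad\hbox{if } t \le \pi\,.
\end{gather*}
The first inequality follows from $\cos\vt \ge 1-\sin\vt$ if
$d \le \frac14$, and from $\mu \le 2\sin\vt$ if $d > \frac14$. The
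second one holds because $y\cos y \le \sin y$ on $[0,\pi]$. The third
one is clear if $t \le 3\pi/4$, since then $\mu \le t \le 4\sin t$. If
$3\pi/4 \le t \le \pi$, we have $-\cos t \ge \frac12$, and
$w \ge \mu - \sin t$ because
$\mu \le \sin\phi \le \sin t + (\phi-\vt)$.

By Lemma~\ref{lem:d}, $t \le \pi$ wherever $R_d > 0$. Elsewhere
$|R_d| \le d\,\Sigma^2$. We thus deduce from \eqref{eq:weighted} and
\eqref{eq:Q} that
\[
  \frac12\int\mu\Bigl(E + (R_d)_+\frac{|\psi|^2}{|\zeta|^2}\Bigr)\dd x
  \,\le\, |\langle T\psi,we^{i\vt}\psi\rangle| + 6Q
  + Cd\int\mu\,\Sigma^2\frac{|\psi|^2}{|\zeta|^2}\dd x\,.
\]
By \eqref{eq:scalar}, \eqref{eq:wprime} and \eqref{eq:gPi},
\[
  |\langle T\psi,we^{i\vt}\psi\rangle| \,\lesssim\,
  \int\mu|g|\Bigl(|U| + d\,\Sigma\frac{|\psi|}{|\zeta|}\Bigr)\dd x
  \,\lesssim\, (\Pi\,\cE)^{1/2}\,.
\]
With \eqref{eq:Ubound} and Lemma~\ref{lem:hardy}, this gives
$\cE \lesssim (\Pi\,\cE)^{1/2} + \kappa Q$, hence \eqref{eq:coer1}.

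Where $|\zeta| > \ell$, we have $\sin\phi \le 9\mu$ and
$\Sigma \le 4|\zeta|$. Where $R_d > 0$, we have
$\sin\vt = \sin(2\phi-t) \le 2\sin\phi + \sin t$ and $R_d \le N^2$. So
\eqref{eq:coer2} follows from \eqref{eq:Ubound} and \eqref{eq:Q}.

Finally, inserting \eqref{eq:scalar} into the definition of $Q$, we find
\[
  Q - P \,=\, \Im\int 2ie^{i\vt}\sin\phi\,
  \bigl(d\,\Sigma\,\bar g_1 - N\bar g_2\bigr)\frac{\psi}{|\zeta|}\dd x\,.
\]
Hence $|Q-P| \lesssim (\Pi\,\cE)^{1/2}$ by \eqref{eq:gPi}. Using
\eqref{eq:coer1} and Young's inequality, we obtain \eqref{eq:coer3}.
\end{proof}

\begin{lem}\label{lem:resolvent}
The operator $G$ has no spectrum in the half-plane $\Re s > 0$.
Moreover, if $\inf_x|\zeta| \ge 8$, then
$\|U\|_{L^2} \lesssim \|g\|_{L^2}$.
\end{lem}

\begin{proof}
For fixed $s,m,k$, the weight $\mu$ is bounded away from zero, and
$|P| \le \|F\|_{L^2}\|U\|_{L^2}$. Thus \eqref{eq:coer1} and
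\eqref{eq:coer3} bound $\|\psi\|_1$ in terms of $\|f\|$, and
\eqref{eq:res} gives $\|\xi\| \le C(s,m,k)\|(s-G)\xi\|$ for all
$\xi \in X_{m,k}$. So $G$ has no approximate eigenvalue in the right
half-plane. The first claim follows, because $\sigma(G)$ is compact and
its boundary consists of approximate eigenvalues.

If $|\zeta| \ge 8$, then \eqref{eq:IBP} and the bounds
$V_0,\Sigma,N \le 2$ give
$|\langle(T-\Lambda)\psi,\psi\rangle| \le \frac38\|\psi\|_1^2$. Testing
\eqref{eq:scalar} with $\psi$, we obtain the second claim.
\end{proof}

\section{Integrated bounds on vertical lines}\label{sec4}

We fix $f \ne 0$, normalized so that $\|F\|_{L^2} = 1$, and we regard
$U,Q,P,\cE,\Pi$ as functions of $s$. Note that $U$ is holomorphic with
values in $L^2$, and that $\int_\R\Pi\dd\tau = \pi$. We have
$\chi = \chi_1 + \psi/\gamma$, and
$\int_\R\|\chi_1\|_{L^2}^2\dd\tau \le \pi\|f\|^2$. To prove
\eqref{eq:intres}, it is therefore sufficient to show that
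\begin{equation}\label{eq:goal}
  \sup_{0<a\le8}\,\int_\R Y\dd\tau \,\lesssim\, 1\,,
  \qquad\hbox{where}\quad Y \,=\, \int S^2\sin^2\phi\,|\psi|^2\dd x\,.
\end{equation}

\subsection{Control of the critical layer}\label{sec41}

The quantity $Y$ measures $\psi$ near the critical layer $\Re\zeta = 0$.
It is much smaller than $Q+\Pi$ when the Richardson number is not small
near that layer. We need this gain to avoid logarithmic losses, and we
encode it in the weight $\omega = \omega(s) \in (0,1]$ defined by
\begin{equation}\label{eq:omega}
  \omega^{10} \,=\, \min\biggl\{1\,,\ \inf_{d_*(x)>0}
  \frac{\lambda^{1/3} + \ell^{-1}(\Re\zeta(x))_+}{d_*(x)}\biggr\}\,.
\end{equation}
If $\lambda \ge 1$, then $\omega = 1$. If $\lambda \le 1$, then
$\omega \ge \lambda^{1/30}$. The function $\omega$ is locally Lipschitz,
and
\begin{equation}\label{eq:omegaprop}
  0 \,\le\, \partial_a\omega \,\le\, \frac{\omega}{a}\,, \qquad
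  0 \,\le\, \partial_\tau\omega \,\le\, \frac{\lambda^{2/3}}{a}\,\omega\,,
  \qquad d\,\omega^{10} \,\le\, \lambda^{1/3}\,.
\end{equation}
Indeed, the bounds on the logarithmic derivatives hold for each
quotient in \eqref{eq:omega}. For the last inequality, observe that
$\delta(x) > 0$ implies $\Re\zeta(x) < 0$, hence
$d_*(x)\,\omega^{10} \le \lambda^{1/3}$.

\begin{lem}\label{lem:layer}
We have $Y \lesssim \omega\,(Q+\Pi)$.
\end{lem}

\begin{proof}
Let $B = Q+\Pi$. If $\lambda \ge 1$, then $\sin\phi \le 9\mu$ and
$\kappa = \omega = 1$, so the result follows from \eqref{eq:coer1}.
Assume that $\lambda < 1$, and let $\sigma \in (0,1]$. Where
$|\zeta| > \sigma\ell$, we have $\sin^2\phi \le 9\lambda\sigma^{-2}\mu$.
By \eqref{eq:profile} and \eqref{eq:phi}, we also have
$S^2\sin^2\phi \lesssim \lambda(\Sigma/\ell)^{1/3}\phi'$. Hence
\begin{equation}\label{eq:split}
  Y \,\lesssim\, \frac{\lambda}{\sigma^2}\,\cE +
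  \lambda\int_{|\zeta|\le\sigma\ell}(\Sigma/\ell)^{1/3}|\psi|^2\phi'\dd x\,.
\end{equation}
If $d > \frac14$, we take $\sigma = 1$. Lemma~\ref{lem:hardy} and
\eqref{eq:coer1} give $Y \lesssim \lambda\cL B \lesssim \omega B$.

Suppose now that $d \le \frac14$, so that $\cE \lesssim B$. Let $x_0$
be such that $|\zeta(x_0)| \le \ell$. On $[x_0-1,x_0]$ we have
$|\zeta| \le 5\ell$, hence $\lambda/13 \le \mu \le 2\sin(\phi-\vt)$. As
$Z_0 \le 2Z_d$, we obtain
\begin{equation}\label{eq:local}
  \lambda\int_{[x_0-1,x_0]}\Bigl\{|\psi'|^2 + \Bigl(1 +
  \frac{Z_0}{|\zeta|} + \frac{N^2}{|\zeta|^2}\Bigr)|\psi|^2\Bigr\}\dd x
  \,\lesssim\, B\,.
\end{equation}
In particular $\lambda|\psi(x_0)|^2 \lesssim B$. Since
$\int\phi'\dd x \le \pi$, estimate \eqref{eq:split} with $\sigma = 1$
gives $Y \lesssim B$. This is sufficient if $\omega \ge \frac14$.

It remains to treat the case where $\eta := 2\omega < \frac12$. We
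choose $x_1$ such that
\[
  \sigma \,:=\, \lambda^{1/3} + \ell^{-1}(\Re\zeta(x_1))_+
  \,\le\, \eta^{10}d_1\,, \qquad d_1 \,:=\, d_*(x_1)\,,
\]
and we use \eqref{eq:split} with this value of $\sigma$. As
$\lambda/\sigma^2 \le \sigma \le \eta$, the first term is
$\cO(\eta B)$. So is the contribution of the points where
$\Sigma \le \eta^3\ell$. It is thus enough to prove that
\begin{equation}\label{eq:point}
  \lambda|\psi(x_0)|^2 \,\lesssim\, \eta B \qquad\hbox{if}\quad
  |\zeta(x_0)| \le \sigma\ell \quad\hbox{and}\quad
  \Sigma(x_0) > \eta^3\ell\,.
\end{equation}
Let $h = 12\sigma/\eta^3 \le 12d_1\eta^7 \le \eta$ and
$\cJ = [x_0-h,x_0]$, so that $|\zeta| \le 5h\ell$ on $\cJ$. We claim
that
\begin{equation}\label{eq:mass}
  \int_\cJ\Bigl(\frac{Z_0}{|\zeta|} + \frac{N^2}{|\zeta|^2}\Bigr)\dd x
  \,\gtrsim\, \frac1\eta\,.
\end{equation}
If $\Sigma(x) < \eta^3\ell/2$ for some $x \in \cJ$, then
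\[
  Z_0(\cJ) \,\ge\, V_0(x) - V_0(x_0) \,\ge\, \Sigma(x_0) - \Sigma(x)
  \,\ge\, \eta^3\ell/2\,,
\]
and the integral is at least $\eta^3/(10h) \gtrsim 1/\eta$. Otherwise,
for $x$ in the left half of $\cJ$,
\[
  \Re\zeta(x) \,\ge\, -\sigma\ell + h\eta^3\ell/4 \,=\, 2\sigma\ell
  \,>\, \Re\zeta(x_1)\,.
\]
Thus $x < x_1$, $d_*(x) \ge d_1$, and $N(x)^2 \ge d_1\eta^6\ell^2/8$.
The integral is then at least $d_1\eta^6/(400h) \gtrsim 1/\eta$. This
proves \eqref{eq:mass}.

By \eqref{eq:local} and \eqref{eq:mass}, we have
$\lambda\min_\cJ|\psi|^2 \lesssim \eta B$. Since
$|\psi(x_0)|^2 \le 2\min_\cJ|\psi|^2 + 2h\int_\cJ|\psi'|^2\dd x$,
estimate \eqref{eq:point} follows.
\end{proof}

\subsection{End of the proof of Proposition~\ref{prop:main}}\label{sec42}

Let $b(a) = \lambda^{1/100}$ if $\lambda \le 1$, and $b(a) = 0$
otherwise, so that $\int_0^8 b(a)a^{-1}\dd a = 100$. As $\kappa = 1$
unless $d > \frac14$, the last inequality in \eqref{eq:omegaprop} gives
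$\omega(\kappa-1) \lesssim b(a)$. We define
\[
  I(a) \,=\, C_1 + \int_\R\omega\,(P + C_0\Pi)\dd\tau\,,
  \qquad 0 < a \le 8\,.
\]
By \eqref{eq:coer3}, $P + C_0\Pi \ge \frac12Q - C_0(\kappa-1)\Pi$. So,
if the constant $C_1$ is large enough,
\begin{equation}\label{eq:Ilower}
  I \,\ge\, 1 + \frac12\int_\R\omega Q\dd\tau\,, \qquad
  \int_\R\omega\,(Q+\cE)\dd\tau \,\lesssim\, \cL I\,,
\end{equation}
where the second bound uses \eqref{eq:coer1}. In view of
Lemma~\ref{lem:layer}, estimate \eqref{eq:goal} follows once we show
that $I(a) \lesssim 1$. This is true for $a = 8$, by
Lemma~\ref{lem:resolvent} and \eqref{eq:gbound}.

The same lemma and Cauchy's formula show that $U$, $g$ and their
derivatives in $s$ are $\cO(|\tau|^{-1})$ in $L^2$ as
$|\tau| \to \infty$, locally uniformly in $a$, for fixed $m$ and $k$.
Hence $I$ is locally Lipschitz, and we may differentiate under the
integral sign and integrate by parts in $\tau$. Since
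$0 \le \partial_a\omega \le \omega/a$ and $Q \ge 0$, we first have
\[
  \int_\R\partial_a\omega\,(P+C_0\Pi)\dd\tau \,\ge\, -C\,\frac{b(a)}{a}\,.
\]
Next we observe that $\Pi = \Im\int F^2\zeta^{-1}\dd x$, and that
$\partial_a = -i\partial_\tau$ on the holomorphic functions $U$ and
$\zeta^{-1}$. Integrating by parts in $\tau$, we obtain
\[
  \Bigl|\int_\R\omega\,\partial_a(P+C_0\Pi)\dd\tau\Bigr|
  \,\lesssim\, I_1 + I_2 + I_3 + I_4\,,
\]
where, all integrals being taken with respect to ${\rm d}x\dd\tau$,
\begin{align*}
  I_1 &= \iint\omega|\partial_sg||U|\,, &
  I_2 &= \iint\partial_\tau\omega\Bigl(|g||U| + \frac{F^2}{|\zeta|}\Bigr)\,,\\
  I_3 &= \iint_{|\zeta|>\ell}\omega|\nabla\vt||g||U|\,, &
  I_4 &= \iint_{|\zeta|\le\ell}\omega|\nabla\vt||g||U|\,.
\end{align*}
We estimate each term using the Cauchy-Schwarz inequality,
\eqref{eq:gbound} and \eqref{eq:Ilower}. Note that $I_2 = I_4 = 0$ if
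$\lambda > 1$.

\smallskip\noindent 1) Since $\mu \ge a/(8+|\zeta|)$, we have
$\iint|\partial_sg|^2/\mu \lesssim 1/a$. Thus
$I_1 \lesssim (\cL I/a)^{1/2}$.

\smallskip\noindent 2) By \eqref{eq:omegaprop},
$\int(\partial_\tau\omega)^2\omega^{-1}\dd\tau \le \lambda^{2/3}/a$.
Moreover $\int|g||U|\dd x \lesssim (\cE/a)^{1/2}$ and
$\int|\zeta|^{-2}\dd\tau = \pi/a$. Thus, for $\lambda \le 1$,
\[
  I_2 \,\lesssim\, \frac{\lambda^{1/3}}{a}\,(\cL I)^{1/2}
  \,\lesssim\, \frac{b(a)}{a}\,I^{1/2}\,.
\]

\noindent 3) By \eqref{eq:grad}, $\vt$ is nonincreasing in $\tau$, and
for every $x$
\[
  \int_\R\frac{|\nabla\vt|^2\dd\tau}{(1+|\zeta|)^2(\sin\phi+\sin\vt)}
  \,\le\, \frac8a\int_0^\pi\frac{{\rm d}\vt}{a+\sin\vt}
  \,\lesssim\, \frac1a\log\frac{16}{a}\,.
\]
Using \eqref{eq:coer2}, we deduce that
$I_3 \lesssim \bigl(a^{-1}\log(16/a)\,\cL I\bigr)^{1/2}$.

\smallskip\noindent 4) As $\vt \le 2\pi d$, it follows from
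\eqref{eq:omegaprop} that $\omega \lesssim \lambda^{1/30}\vt^{-1/10}$.
By \eqref{eq:grad} again, for every $x$,
\[
  \int_\R\omega|\nabla\vt|^2\dd\tau \,\lesssim\,
  \frac{\lambda^{1/30}}{a}\int_0^\pi\vt^{-1/10}\dd\vt
  \,\lesssim\, \frac{\lambda^{1/30}}{a}\,.
\]
Since $\mu \ge a/9$ where $|\zeta| \le \ell$, we find for
$\lambda \le 1$ that
$I_4 \lesssim a^{-1}\lambda^{1/60}(\cL I)^{1/2}
\lesssim a^{-1}b(a)I^{1/2}$.

\smallskip
Finally $\cL \lesssim \log(16/a)$, because $\lambda \ge a$. Altogether,
for almost every $a \in (0,8)$,
\[
  \frac{{\rm d}I}{{\rm d}a} \,\ge\, -C\Bigl(\frac{b(a)}{a} +
  \frac{\log(16/a)}{a^{1/2}}\Bigr)I^{1/2}\,.
\]
The integral over $(0,8)$ of the function in parentheses is a universal
constant. Hence $I(a)^{1/2} \le I(8)^{1/2} + C \lesssim 1$, which proves
\eqref{eq:goal} and Proposition~\ref{prop:main}. \qed

\section{Optimality results}\label{sec5}

\subsection{Resonant growth}\label{sec51}

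In this subsection, constants may depend on the profile $W$.

\begin{prop}\label{prop:lower}
Under assumptions A1 and A2, there exists $C_* > 0$ such that
\[
  \|e^{tL}\| \,\ge\, e^{-C_*\rho}\,t^{3/2} - C_*
  \qquad\hbox{whenever}\quad \rho \ge C_*\,, \quad t \ge C_*\,, \quad
  W(\rho)\,t^4 \le 1\,.
\]
\end{prop}

Theorem~\ref{thm:lower} follows by taking $\rho$ large and fixed if $W$
has bounded support, and $\rho = (5\log t)^{1/2}$ for the Lamb-Oseen
vortex.

\begin{proof}
We take $m = 1$ and $k \ge 1$. Let $W_\rho = W1_{\{r<\rho\}}$. We
define $\tilde Z$ and $\tilde N$ like $Z_0$ and $N$, with $W_\rho$ in
place of $W$ and $\Omega$ unchanged. Let $\tilde G$ be the generator of
system \eqref{eq:system} with $\tilde Z, W_\rho$ in place of $Z_0, W$.
By \eqref{eq:IBP}, $\|G - \tilde G\| \le 2W(\rho) \le 2t^{-4}$.
Duhamel's formula and Theorem~\ref{thm:main} give
\[
  \sup_{0\le t'\le t}\|e^{t'\tilde G} - e^{t'G}\| \,\le\,
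  Ct^{-3/2}\sup_{0\le t'\le t}\|e^{t'\tilde G}\|\,.
\]
For large $t$, the last supremum is therefore $\cO(t^{3/2})$, and
$\|e^{t\tilde G} - e^{tG}\| \le C$. By \eqref{eq:sup} and
\eqref{eq:Gnorm}, it suffices to find $k$ such that
$\|e^{t\tilde G}\| \ge e^{-C\rho}t^{3/2}$.

\smallskip\noindent{\bf Step 1: a neutral mode.}
Let $c = \Omega(3\rho)$ and $\zeta = \Omega - c$. As $r^2\Omega \to 1$
at infinity, we have $\zeta \ge \Omega/2 \ge C^{-1}(1+r)^{-2}$ for
$r \le 2\rho$, if $\rho$ is large. Consider the nonnegative measure
$\cV = \tilde Z/\zeta + \tilde N^2/\zeta^2$, supported in
$\{r \le \rho\}$. Explicitly,
\begin{equation}\label{eq:V}
  \cV\dd x \,=\, -\frac{K}{\zeta}\dd\Bigl(\frac{W_\rho}{K^2}\Bigr)
  + \frac{2k^2r\,\Omega W_\rho}{K\zeta^2}\dd r\,.
\end{equation}
We have $q \le J/r^2$, see \eqref{eq:Jq}, so $q$ is integrable on
$(0,\infty)$. For $k$ in a bounded interval, an integration by parts
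shows that the total mass of $\cV$ is at most
\[
  -C\int(1+r)^3\dd\Bigl(\frac{W_\rho}{K^2}\Bigr) + C\int q\dd r
  \,\le\, C + C\int(W+q)\dd r \,<\, \infty\,,
\]
uniformly in $\rho$. Similarly, the mass of $\{r \le r_0\}$ tends to
zero with $r_0$, uniformly in $\rho$ and $k$.

Point evaluations are uniformly bounded on $H^1(\R)$. Hence the form
$\int\cV|\psi|^2\dd x$ defines a nonnegative trace class operator on
$H^1(\R)$, whose eigenvalues $\sigma_1(k) \ge \sigma_2(k) \ge \dots$
satisfy $\sum_n\sigma_n(k) \le C\int\cV\dd x$. We can thus fix $n$,
independent of $\rho$, such that $\sigma_n(1) < 1$. In terms of
$p = K^{1/2}\psi$, we have
\[
  \|\psi\|_1^2 \,=\, \int_0^\infty\Bigl(\frac{r}{K^2}|\partial_rp|^2 +
  \frac{|p|^2}{r}\Bigr)\dd r\,, \qquad
  \int\cV|\psi|^2\dd x \,\ge\, \int_0^\rho 4q\,\nu^2\frac{|p|^2}{r}\dd r\,.
\]
Let $p$ vary in a fixed $n$-dimensional space of smooth functions,
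compactly supported in a subinterval of $(0,1)$ where $q \ge \frac34$.
Letting $k \to \infty$, we see by the min-max principle that
$\sigma_n(k_1) > 1$ for some $k_1 > 1$ independent of $\rho$. When both
forms are written in terms of $p$, the relative variation of their
coefficients with $k$ is continuous, uniformly in $r$. So $\sigma_n$ is
continuous, and $\sigma_n(k) = 1$ for some $k \in [1,k_1]$. We obtain a
real function $w$ such that
\[
  \Lambda w \,=\, \cV w\,, \qquad \|w\|_1^2 \,=\, \int\cV w^2\dd x \,=\, 1\,.
\]

\noindent{\bf Step 2: its size at the critical radius.}
As $w$ is bounded, the mass estimates above provide a point with
$r \in [C^{-1},\rho]$ where $|w| \ge C^{-1}$. We have
\[
  w' \,=\, Dw - \alpha w\,, \qquad (Dw)' \,=\, \alpha Dw + w - \cV w\,,
\]
and the region $C^{-1} \le r \le 5\rho$ has length $\cO(\rho)$ in the
variable $x$. By Gr\"onwall's lemma, $|w| + |Dw| \ge e^{-C\rho}$ for
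$2\rho \le r \le 5\rho$. For $r > \rho$, the function $Dw$ is uniformly
bounded and $-(wDw)(x) = \int_x^\infty(|Dw|^2+w^2)$. It follows that
\begin{equation}\label{eq:wlower}
  |w| \,\ge\, e^{-C\rho} \qquad\hbox{for}\quad 2\rho \le r \le 4\rho\,.
\end{equation}

\noindent{\bf Step 3: the growing solution.}
Let $\varphi$ be a cut-off function, with uniformly bounded derivative,
equal to $1$ for $r \le \rho$ and to $0$ for $r \ge 2\rho$. We define
$(\chi,\beta)$ by
\begin{gather*}
  (\partial_t+i\Omega)\chi \,=\, e^{-ict}w\,, \qquad
  (\partial_t+i\Omega)\beta \,=\, 2\nu\Omega\chi\,, \\
  (\chi,\beta)|_{t=0} \,=\, \varphi w\,\Bigl(\frac{1}{i\zeta}\,,\,
  -\frac{2\nu\Omega}{\zeta^2}\Bigr)\,.
\end{gather*}
The initial data have norm at most $C\rho^4$. For $r \le \rho$, the
solution is $e^{-ict}$ times its initial value. Hence
$i\tilde Z\chi - \nu W_\rho\beta = e^{-ict}\cV w = e^{-ict}\Lambda w$,
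which means that $(\chi,\beta)$ is a trajectory of $e^{t\tilde G}$. For
$r \ge 2\rho$,
\[
  \beta(t) \,=\, 2\nu\Omega\,w\,e^{-i\Omega t}
  \int_0^t(t-t')\,e^{i\zeta t'}\dd t'\,.
\]
Since $|\zeta'| \le 2$, we have $|\zeta| \le 1/t$ on the $x$-interval of
length $1/t$ centered at the point $r = 3\rho$. There the last integral
has modulus at least $t^2/4$. With \eqref{eq:wlower}, we conclude that
$\|\beta(t)\|_{L^2} \ge e^{-C\rho}t^{3/2}$.
\end{proof}

\subsection{An unstable vortex with decreasing vorticity}\label{sec52}

We finally prove Theorem~\ref{thm:unstable}, for fixed $m \ge 2$ and
$k > 0$. With $s = -imc$ and $p = K^{1/2}\psi$, the equation $T\psi = 0$
becomes
\begin{equation}\label{eq:ODE}
  r\partial_r\Bigl(\frac{m^2r}{K^2}\partial_rp\Bigr) = (m^2+\cU)p\,,
  \quad \cU = \frac{m^2r\,\partial_r(W/K^2)}{\Omega-c}
  - \frac{k^2r^2\Phi}{K^2(\Omega-c)^2}\,.
\end{equation}
It suffices to find a nontrivial solution of finite energy (that is,
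with $\psi \in H^1$) for some $c$ with $\Im c > 0$. Indeed, $s$ is then
an eigenvalue of $G$ by \eqref{eq:res}, so that $s \in \sigma(L_{m,k})$
by \eqref{eq:Gnorm}. Under H1, the spectrum of $L_{m,k}$ outside the
imaginary axis consists of eigenvalues \cite[Section~2.3]{GS2}.

We denote by $\cU_\epsilon$ the potential associated with
\eqref{eq:Weps}, for which
\[
  \Omega_\epsilon(r) \,=\, \frac{1}{1+r^2} + \frac{A}{1+r^2/\epsilon^2}\,.
\]
The value $\epsilon = 0$ refers to the Kaufmann-Scully vortex. If $p$
solves \eqref{eq:ODE}, the function $y = m^2r\,\partial_rp/(K^2p)$
satisfies the Riccati equation
\begin{equation}\label{eq:riccati}
  r\partial_ry \,=\, m^2 + \cU - \frac{K^2}{m^2}\,y^2\,.
\end{equation}
We write $y_-^\epsilon$ and $y_+^\epsilon$ for the functions associated
with the solutions of finite energy near zero and near infinity,
respectively.

\smallskip\noindent{\bf Step 1: a Kelvin mode for $\epsilon = 0$.}
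For real $c > 1$, consider the form
\[
  \mathfrak{t}_c(p) \,=\, \int_0^\infty\Bigl(\frac{m^2r^2}{K^2}
  |\partial_rp|^2 + (m^2+\cU_0)|p|^2\Bigr)\frac{{\rm d}r}{r}\,.
\]
It is a compact perturbation of $m^2\|\psi\|_1^2$, because $\cU_0$ is
bounded and vanishes at both ends. It is coercive for large $c$. It
takes negative values for $c$ close to $1$, because
$\cU_0 \sim -4k^2/(mr)^2$ as $r \to 0$ when $c = 1$. Let $c_0 > 1$ be
the largest value for which $\mathfrak{t}_c$ is not coercive. Then
$\mathfrak{t}_{c_0}$ is nonnegative and has a nontrivial kernel, which
is spanned by a positive function.

Given $r_1 > 0$, the function $\cM_0(c) = y_-^0(r_1) - y_+^0(r_1)$ is
therefore holomorphic near $c_0$, real for real $c$, and zero at $c_0$.
For $c > c_0$ it equals $\mathfrak{t}_c(p) > 0$, where $p$ is obtained by
gluing the two solutions, normalized by $p(r_1) = 1$. Hence
\begin{equation}\label{eq:M0}
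  \cM_0(c) \,\sim\, b_0(c-c_0)^n \quad\hbox{as } c \to c_0\,,
  \qquad\hbox{with } b_0 > 0 \hbox{ and } n \ge 1\,.
\end{equation}
We now fix $A = 2(c_0-1)$, so that this mode has a critical layer near
$r = \epsilon$.

\smallskip\noindent{\bf Step 2: the small core.}
In the variable $\varrho = r/\epsilon$, the coefficients of
\eqref{eq:ODE} are rational functions of $(\varrho,\epsilon,c)$. For
$(\epsilon,c) = (0,c_0)$, the rescaled equation reads
\begin{equation}\label{eq:inner}
  (\varrho\,\partial_\varrho)^2p \,=\, \Bigl(m^2 +
  \frac{16\varrho^2}{(\varrho^2-1)(\varrho^2+1)^2}\Bigr)p\,.
\end{equation}
For $(\epsilon,c)$ near $(0,c_0)$, we take the solution
$p \sim \varrho^m$ at the origin and continue it along the real axis,
passing above $\varrho = 1$ on a small fixed half-circle. The result
depends holomorphically on $(\epsilon,c)$. If $\epsilon$ is real and
$\Im c > 0$, the zero of $\Omega_\epsilon - c$ near $\varrho = 1$ lies
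in the lower half-plane, since $\Omega_\epsilon$ is decreasing. In that
case the continuation agrees with the solution on the real axis. We use
it to extend $y_-^\epsilon$ to all $c$ near $c_0$.

Consider this solution for \eqref{eq:inner}. Near $\varrho = 1$,
Frobenius' method gives
\[
  p \,=\, p_2 + 2p(1)\,p_1\log(1-\varrho)\,,
\]
where $p_1,p_2$ are real analytic and $p_1$ is the solution with
$p_1(1) = 0$, $\partial_\varrho p_1(1) = 1$. We claim that $p(1) \ne 0$.
The function $p_* = \varrho(1-\varrho^2)/(1+\varrho^2)$ solves
\eqref{eq:inner} with $m = 1$. If $p(1) = 0$, then $v = p/p_*$ is smooth
on $[0,1]$, and an integration by parts yields
\[
  \int_0^1\Bigl(\varrho\,p_*^2\,(\partial_\varrho v)^2 +
  \frac{m^2-1}{\varrho}\,p^2\Bigr)\dd\varrho \,=\, 0\,,
\]
which is impossible. Along the half-circle the logarithm acquires the
imaginary part $-\pi$, so that
\begin{equation}\label{eq:flux}
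  \varrho\Im(\bar p\,\partial_\varrho p) \,=\, -2\pi\,p(1)^2 \,<\, 0
  \qquad\hbox{for } \varrho > 1\,.
\end{equation}
In particular $p$ is not a multiple of the real solution that decays
like $\varrho^{-m}$ at infinity. Thus
$\varrho\,\partial_\varrho p/p \to m$ as $\varrho \to \infty$.

\smallskip\noindent{\bf Step 3: the intermediate region.}
If $|c-c_0| \le A/10$ and $r \ge 2\epsilon$, then
$|\Omega_\epsilon - c| \ge A/5$, and
$|\cU_\epsilon| \le C(r^2+\epsilon^4/r^4)$ for $r \le 1$. By
\eqref{eq:riccati}, whenever $|y-m| = 1$ in that region,
\[
  r\partial_r|y-m| \,\le\, -2m + 1 + C(r^2+\epsilon^4/r^4)\,.
\]
We fix $r_1$ small and $\varrho_1 \ge 2$ large, so that the disk
$|y-m| \le 1$ is forward invariant for
$\epsilon\varrho_1 \le r \le r_1$. The function $y_-^0$ stays in that
disk on $(0,r_1]$. Increasing $\varrho_1$ if needed, we deduce from
Step~2 that $y_-^\epsilon$ stays there on $[\epsilon\varrho_1,r_1]$, for
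small $\epsilon$ and all $c$ in a fixed small closed disk $\Delta$
centered at $c_0$. In particular $\Re(y_-^\epsilon+y_-^0) \ge 2$.
Subtracting the two Riccati equations, we obtain
\[
  r_1^2\,|y_-^\epsilon - y_-^0|(r_1) \,\le\, 2(\epsilon\varrho_1)^2 +
  \int_{\epsilon\varrho_1}^{r_1}|\cU_\epsilon-\cU_0|\,r\dd r
  \,\xrightarrow[\epsilon\to0]{}\, 0\,,
\]
uniformly on $\Delta$. For real $c \in \Delta$, the flux $|p|^2\Im y$ is
constant on $[2\epsilon,r_1]$. It is negative by \eqref{eq:flux}, if
$\Delta$ and $\epsilon$ are small enough. Hence
$\Im y_-^\epsilon(r_1) < 0$.

\smallskip\noindent{\bf Step 4: matching.}
The Dirichlet problem for $\mathfrak{t}_{c_0}$ on $(r_1,\infty)$ is
coercive, and $\cU_\epsilon \to \cU_0$ uniformly on that interval. So,
for $\Delta$ small, $y_+^\epsilon(r_1)$ is holomorphic on $\Delta$, real
for real $c$, and converges uniformly to $y_+^0(r_1)$. The holomorphic
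functions $\cM_\epsilon = y_-^\epsilon(r_1) - y_+^\epsilon(r_1)$ thus
converge to $\cM_0$ on $\Delta$, and $\Im\cM_\epsilon < 0$ on the real
diameter.

We follow the argument of $\cM_\epsilon$ along the boundary of the
upper half of $\Delta$, starting from the right endpoint of the
diameter with a value in $(-\pi,0)$. By \eqref{eq:M0}, if $\Delta$ is
small, the argument is $n\pi + o(1)$ at the end of the half-circle, as
$\epsilon \to 0$. It therefore belongs to $(2j\pi-\pi,2j\pi)$ for some
$j \ge 1$, and it remains in that interval along the diameter. By the
argument principle, $\cM_\epsilon$ has $j \ge 1$ zeros with $\Im c > 0$.
Each of them gives a nontrivial solution of \eqref{eq:ODE} with finite
energy. This proves Theorem~\ref{thm:unstable}. \qed

\section{Appendix: bounds on the profile}\label{sec6}

\begin{lem}\label{lem:profile}
Under assumptions A1, A2 and the normalization of
Remark~\ref{rem:normal}, we have $S \le \min(4r,2,2r^{-2})$, and
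estimates \eqref{eq:profile} hold.
\end{lem}

\begin{proof}
By \eqref{eq:OmW} and the definition of $J$,
\begin{equation}\label{eq:Jq}
  J \,=\, \frac{r^2q}{(1-q)^2} \,\ge\, r^2q\,, \qquad
  \partial_r\log(r^2\Omega) \,=\, \frac{2q}{r}\,.
\end{equation}
The function $r^2\Omega$ is at most $\frac14$ at $r = \frac12$, and it
tends to $1$ at infinity. Hence
\[
  \log 4 \,\le\, \int_{1/2}^\infty\frac{2J(1/2)}{r^3}\dd r \,=\, 4J(1/2)\,.
\]
For $r \le \frac12$ we thus have $J \ge \frac14$ and
$S^2 = r^2\Phi/J \le 16r^2$. The remaining bounds on $S$ follow from
$S \le 2\Omega$. Finally $\Sigma = mS/K$, so that
\[
  \frac{S}{\max(1,r)} \,\le\, \frac{\Sigma}{\ell} \,\le\,
  \frac{S}{\min(1,r)} \,\le\, 4\,.
\]
Since $S\max(1,r)^2 \le 2$, the first inequality gives
$S^3 \le 2(\Sigma/\ell)^2$.
\end{proof}

\end{document}
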